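\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Rigidity of time-dependent metrics\\[1ex] without timelike conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-trapping Lorentzian metrics on $\R^{1+n}$ that approach the Minkowski metric like $|(t,x)|^{-m}$ with $m>n+1$. We prove that such a metric is flat if it has no timelike conjugate points, or if it does not scatter timelike geodesics. For compactly supported perturbations, Andersson, Dahl and Howard proved the first statement in 1996 when $n=1$; in higher dimensions they needed an extra assumption on volumes. We remove that assumption by means of a Lorentzian Santal\'o formula, obtained by analytic continuation of integrals over the cone of causal directions. The formula also gives the volume of a spatially compact slab in terms of the proper times of its geodesics, and shows that all product slabs are lens rigid. The decay rate is sharp for $n=1$. Charged particles are treated with the light ray transform.
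\end{abstract}

\section{Introduction}

Let $n\ge1$ and $N=n+1$. We denote points of $\R^{N}$ by $z=(t,x)$, the Minkowski metric by $\eta=dt^2-|dx|^2$, and we put $\langle z\rangle=(1+|z|^2)^{1/2}$. Consider a smooth Lorentzian metric $g$ on $\R^N$ such that
\begin{equation}\label{decay}
|\partial^\alpha(g-\eta)(z)|\le C_\alpha\langle z\rangle^{-m-|\alpha|}\qquad\text{for all }\alpha .
\end{equation}
Except in Section \ref{sec:rate} we assume $m>N$. We orient time so that $\partial_t$ points to the future for large $|z|$. We also assume that $g$ is \emph{non-trapping}: every inextendible causal geodesic tends to infinity at both ends. This holds for all strongly causal metrics, hence for globally hyperbolic ones, and it is automatic when $n=1$ (see \cite{BEE}). The \emph{Hopf rigidity problem} asks whether $g$ must be flat when none of its timelike geodesics has a pair of conjugate points.

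In Riemannian geometry this question is well understood. Tori without conjugate points are flat, by Hopf \cite{Hopf} and Burago--Ivanov \cite{BI}. The same holds for compactly supported perturbations of Euclidean space, by Green--Gulliver \cite{GG} and Croke \cite{Croke}, and for perturbations that decay fast enough, by Guillarmou, Mazzucchelli and Tzou \cite{GMT}. A basic tool here, and in Michel's boundary rigidity problem \cite{Michel}, is Santal\'o's formula. It computes the volume of a region by integrating the lengths of the geodesics that cross it.

In a spacetime the unit timelike vectors at a point form a set of infinite measure, and Santal\'o's integral diverges. Andersson, Dahl and Howard \cite{ADH} solved the Hopf rigidity problem for compactly supported perturbations when $n=1$. They also showed that boundary distances determine the area of a compact Lorentzian surface with spacelike boundary whose timelike geodesics maximize. Their results in higher dimensions carry an additional hypothesis on volumes, and we know of no published work that removes it. Later results on geodesic data concern analytic metrics \cite{LOY} or (conformally) stationary ones \cite{UYZ,Stefanov2,PW}. Oksanen, Rakesh and Salo \cite{ORS1,ORS2} treat general compactly supported perturbations of $\eta$, but their data are boundary measurements for the wave equation. Riemannian intuition is not always a guide: there are non-flat Lorentzian tori without conjugate points \cite{BM}.

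We solve the Hopf rigidity problem stated above in every dimension, with no hypothesis on volumes and without compact support (Theorem \ref{thm:main}). No smallness, symmetry, analyticity or energy condition is imposed. When $n$ is odd, as in the physical case $n=3$, it is enough to know that there are no conjugate points along geodesics that come in at nearly the speed of light. The missing volume identity comes from a Santal\'o formula valid in all dimensions (Theorem \ref{thm:santalo}). With it we also prove that $[0,T]\times\Sigma$ is determined by its timelike lens data, for every closed Riemannian manifold $\Sigma$ (Theorem \ref{thm:slab}).

The plan resembles that of Salazar \cite{Salazar}, who determines time-dependent potentials in a wave equation (see Stefanov \cite{Stefanov1} for scalar potentials). There, families of parallel rays give a Fourier transform on a cone only, and the rest is supplied by analytic continuation. We face the same restriction to a cone. The quantity we need is the volume, which is a Fourier coefficient at the vertex. Our problem is nonlinear and has no support condition, so we continue in an exponent attached to the mass of the particles instead of the frequency. In the last section Salazar's argument is used for the potentials.

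Several other ideas are borrowed. Continuation of powers of the Lorentz form is due to M.~Riesz \cite{Riesz}, and related regularizations give Crofton formulas in pseudo-Riemannian space forms \cite{BFS}. The invariance of integrals of homogeneous functions of critical degree is the principle behind the symplectic residue \cite{Guillemin}. The general route, from the absence of conjugate points to trivial scattering, then to volume, then to flatness, is that of \cite{Croke,ADH,GMT}. The final convexity argument is of the kind used in \cite{Michel,CK}.

Section \ref{sec:gauge} describes the gauge and the relative volume. In Section \ref{sec:go} we study plane waves and show that a metric without timelike conjugate points does not scatter. Section \ref{sec:santalo} contains the analytic continuation, and Section \ref{sec:xray} applies it to integrals along geodesics. The rigidity theorems are proved in Section \ref{sec:main}. Section \ref{sec:rate} gives a counterexample at the critical decay rate for $n=1$, and Section \ref{sec:pot} adds vector and scalar potentials. The asymptotics of geodesics are collected in Appendix A.

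\section{Gauge equivalence}\label{sec:gauge}

A change of coordinates does not create conjugate points, so the metric can be identified only up to the following equivalence.

\begin{defn}
A \emph{gauge transform} is a diffeomorphism $F$ of $\R^N$ such that $|\partial^\alpha(F(z)-z)|\le C_\alpha\langle z\rangle^{1-m-|\alpha|}$ for all $\alpha$. The metrics $g$ and $F^*g$ are then called \emph{gauge equivalent}. The \emph{relative volume} of $g$ is
\[
\cV(g)=\int_{\R^N}\big(|\det g|^{1/2}-1\big)\,dz .
\]
\end{defn}

The integral converges because $m>N$. Fix $\chi\in C_0^\infty(\R^N)$ equal to $1$ near the origin, and let $\chi_R(z)=\chi(z/R)$. Then
\begin{equation}\label{relvol}
\cV(g)=\lim_{R\to\infty}\Big(\int\chi_R\,d\!\vol_g-\int\chi_R\,dz\Big).
\end{equation}

\begin{prop}\label{prop:gauge}
If $F$ is a gauge transform, then $F^*g$ satisfies \eqref{decay} and $\cV(F^*g)=\cV(g)$.
\end{prop}

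\begin{proof}
The first claim follows from the chain rule. For the second, we have $\int\chi_R\,d\!\vol_g=\int\chi_R\circ F\,d\!\vol_{F^*g}$. For large $R$ the function $\chi_R\circ F-\chi_R$ is supported where $|z|$ is comparable to $R$, and it is $O(R^{-m})$ there. Its integral is $O(R^{N-m})$, so \eqref{relvol} gives the result.
\end{proof}

Condition \eqref{decay}, the relative volume and the class of gauge transforms are unchanged by Lorentz transformations of the coordinates. We shall use this to put a given timelike direction at rest.

\section{Geometric optics}\label{sec:go}

Let $Q(z,\zeta)=g^{-1}_z(\zeta,\zeta)$ and let $\phi_s$ be the Hamiltonian flow of $Q/2$, that is, the geodesic flow on $T^*\R^N$. We write $\pi$ for the projection to the base and $\cC_g$ for the bundle of nonzero future causal covectors. It is a manifold with boundary $\{Q=0\}$. For the Minkowski metric,
\[
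\cC_\eta=\R^N\times C,\qquad C=\{p=(p_0,p'):p_0\ge|p'|,\ p\ne0\},
\]
and we set $Q_0(p)=p_0^2-|p'|^2$ and $p^\sharp=(p_0,-p')$. A dot denotes the Euclidean inner product. The following standard facts of classical scattering theory are proved in Appendix A.

\begin{lemma}\label{lem:wave}
All causal geodesics are complete. There are symplectic diffeomorphisms $\Omega_\pm:\cC_\eta\to\cC_g$, smooth up to the boundary, characterized by
\[
\phi_s\Omega_\pm(z,p)-(z+sp^\sharp,p)\to0\qquad\text{as }s\to\pm\infty .
\]
They commute with dilations of the fibers, and
\[
Q\circ\Omega_\pm=Q_0,\qquad \phi_s\Omega_\pm(z,p)=\Omega_\pm(z+sp^\sharp,p).
\]
Write $\Omega_\pm(z,p)=(z+a_\pm,p+b_\pm)$. If $|z|$ is large, $\frac12\le|p|\le2$ and $\pm z\cdot p^\sharp\ge-\frac12|z||p|$, then
\begin{equation}\label{est}
|\partial_z^\alpha\partial_p^\beta a_\pm|\le C_{\alpha\beta}|z|^{1-m-|\alpha|},\qquad
|\partial_z^\alpha\partial_p^\beta b_\pm|\le C_{\alpha\beta}|z|^{-m-|\alpha|}.
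\end{equation}
\end{lemma}

We call $p$ the \emph{incoming momentum} of the geodesic through $\Omega_-(z,p)$. The geodesics with a given timelike incoming momentum are the rays of a plane wave. After a dilation of $p$ and a Lorentz transformation we may assume $p=(1,0)$. Put
\begin{equation}\label{defF}
F(s,y)=\pi\Omega_-\big((s,y),p\big),\qquad (s,y)\in\R\times\R^n .
\end{equation}
The curves $s\mapsto F(s,y)$ are unit timelike geodesics. Hence $g(\partial_sF,\partial_{y_j}F)$ does not depend on $s$, and by \eqref{est} it tends to $0$ as $s\to-\infty$. Therefore
\begin{equation}\label{sync}
F^*g=ds^2-\gamma_{jk}(s,y)\,dy_j\,dy_k,\qquad \gamma\ge0 .
\end{equation}

\begin{lemma}\label{lem:focal}
If the geodesics $F(\cdot,y)$ have no conjugate points, then $\det DF>0$ everywhere.
\end{lemma}

\begin{proof}
Since $DF\to I$ as $s\to-\infty$, it suffices to show that $DF$ is invertible. If it is singular at $(s_0,y)$, some nonzero normal Jacobi field $J=\sum w_j\partial_{y_j}F$ vanishes at $s_0$. The normal bundle carries the positive metric $-g$, and Jacobi's equation has the form $J''+KJ=0$ with $K$ symmetric. As $s\to-\infty$ we have $K=O(|s|^{-m-2})$, $J$ bounded and $J'\to0$. Since there are no conjugate points, the index form
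\[
I(U)=\int\big(|U'|^2-\langle KU,U\rangle\big)\,ds
\]
is nonnegative on continuous, piecewise smooth normal fields of compact support.

Let $U_L$ equal $J$ on $[-L,s_0]$, equal $(2+s/L)$ times the parallel transport of $J(-L)$ on $[-2L,-L]$, and vanish elsewhere. Then
\[
I(U_L)=-\langle J',J\rangle(-L)+O(L^{-1})\to0\qquad\text{as }L\to\infty .
\]
Choose a smooth normal field $W$ supported near $s_0$ with $W(s_0)=-J'(s_0)\neq0$. Integration by parts gives
\[
I(U_L+\epsilon W)=I(U_L)-2\epsilon|J'(s_0)|^2+\epsilon^2I(W).
\]
This is negative if we take $\epsilon>0$ small and then $L$ large, a contradiction.
\end{proof}

We now follow the plane wave into the distant future.

\begin{prop}\label{prop:scatter}
Let $\cP$ be an open cone in the interior of $C$. If no geodesic with incoming momentum in $\cP$ has conjugate points, then $\Omega_+=\Omega_-$ on $\R^N\times\cP$.
\end{prop}

\begin{proof}
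Let $S=\Omega_+^{-1}\Omega_-$. Fix $p\in\cP$, normalize it to $(1,0)$ as above, and write
\[
S\big((0,y),p\big)=\big(Y(y),P(y)\big).
\]
For $R=|y|$ large, divide the base variable by $R$. By \eqref{est}, both $\Omega_+$ and $\Omega_-$ then differ from the identity by $O(R^{-m})$, with all derivatives, in a neighborhood of $((0,y/R),p)$ of fixed size. By the inverse function theorem so does $S$. Thus
\begin{equation}\label{farY}
Y(y)=(0,y)+O(|y|^{1-m}),\qquad P(y)=p+O(|y|^{-m}),
\end{equation}
and each derivative of the remainders gains a factor $|y|^{-1}$.

The outgoing line $s\mapsto Y+sP^\sharp$ has the equation $x=X(y)+tv(y)$, where
\[
v=\xi/\langle\xi\rangle,\qquad \xi=-P',\qquad X=Y'-Y_0v .
\]
Consider the polynomial
\[
D(t,y)=\det\big(DX(y)+t\,Dv(y)\big)=\sum_{k=0}^n d_k(y)\,t^k .
\]
We claim that it does not depend on $t$.

For fixed $t$, the map $\Psi=X+tv$ satisfies $\Psi-y=O(|y|^{1-m})$ and $D\Psi-I=O(|y|^{-m})$. Stokes' theorem, applied to the form $\Psi_1\,d\Psi_2\wedge\dots\wedge d\Psi_n$, gives $\int_{|y|<R}(D(t,y)-1)\,dy=O(R^{n-m})$. Since $t$ is arbitrary, the coefficients $d_k$ with $k\ge1$ are integrable and
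\begin{equation}\label{meanzero}
\int_{\R^n}d_k(y)\,dy=0,\qquad 1\le k\le n .
\end{equation}

Next keep $y$ in a bounded set and let $s\to+\infty$. By \eqref{est}, the difference $F-Y-sP^\sharp=a_+(Y+sP^\sharp,P)$ and its first $y$-derivatives are $O(s^{1-m})$, and its $s$-derivative is $O(s^{-m})$. So the geodesic $F(\cdot,y)$ is eventually a graph $x=x(t,y)$, with
\[
\partial_yx(t,y)=DX+t\,Dv+O(t^{1-m}).
\]
We have $\det DF=\partial_sF_0\,\det\partial_yx$ and $\partial_sF_0>0$. Lemma \ref{lem:focal} therefore yields
\[
0<\det\partial_yx(t,y)=D(t,y)+O(t^{n-m})\qquad\text{as }t\to+\infty .
\]
It follows that $d_n\ge0$, so $d_n\equiv0$ by \eqref{meanzero}. The same reasoning applies in turn to $d_{n-1},\dots,d_1$, which proves the claim.

The image of $\R^N\times\{p\}$ under $S$ is a Lagrangian submanifold of $\{Q_0=1\}$, ruled by the outgoing lines. Cutting it at $t=0$ we see that $y\mapsto(X,\xi)$ is an immersion and that $(D\xi)^TDX$ is symmetric. Also $Dv=G\,D\xi$, where $G>0$ is the Hessian of $\langle\xi\rangle$. Suppose that $(DX+iG\,D\xi)w=0$ for some $w\in\mathbb C^n$. Pairing with $\overline{D\xi\,w}$ and taking imaginary parts gives $D\xi\,w=0$. Then $DX\,w=0$, and so $w=0$. Hence $\det DX=D(0,y)=D(i,y)\ne0$.

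The matrix $B=D\xi\,(DX)^{-1}$ is thus defined and symmetric, and $\det(I+tGB)=1$ for all $t$. Since $GB$ is similar to a symmetric matrix, $B=0$. So $P$ is constant, and $P=p$ by \eqref{farY}.

As $S$ commutes with the free flow and with dilations, we have shown that $S(z,p)=(z+\delta(z,p),p)$ on $\R^N\times\cP$. The map $S$ is symplectic, so $\sum_j dp_j\wedge d\delta_j=0$, which forces $\partial_z\delta=0$. Finally \eqref{farY} gives $\delta=0$.
\end{proof}

\section{Santal\'o's formula}\label{sec:santalo}

In this section $(M,g)$ is any time-oriented Lorentzian manifold of dimension $N$, possibly with boundary. The notations $Q$ and $\cC_g$ keep their meaning. Our aim is a substitute for integration over the unit sphere bundle.

Call \emph{energy} any smooth positive function $E$ on $\cC_g$ that is homogeneous of degree one. Let $d\lambda$ be the Liouville measure, and let $\mu_E$ be the measure on $\{E=1\}$ with $d\lambda=dE\,d\mu_E$ there. In polar coordinates $d\lambda=r^{N-1}dr\,d\mu_E$. So if $u$ is homogeneous of degree $-N$, then for any other energy $E'$
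\begin{equation}\label{critical}
\int_{E=1}u\,d\mu_E=\int_{1\le E'\le e}u\,d\lambda=\int_{E'=1}u\,d\mu_{E'},
\end{equation}
provided that the integrals converge absolutely.

Let $f\in C^\infty(\cC_g)$ be homogeneous of degree zero and supported over a compact subset of $M$. For $\operatorname{Re}\kappa>-1$ define
\[
Z_E(\kappa;f)=\frac1{\Gamma(\kappa+1)}\int_{E=1}f\,Q^\kappa\,d\mu_E .
\]
The integrand has the critical degree when $\kappa=-N/2$, and this value lies outside the half plane of convergence.

On $\{Q=0\}$ the fiber differential of $Q$ is nonzero and annihilates the radial direction. Hence $q=Q$ can be used as a fiber coordinate on $\{E=1\}$ near $\{Q=0\}$. For $b\in C_0^\infty([0,\infty))$ and every integer $k\ge0$,
\begin{equation}\label{parts}
\frac1{\Gamma(\kappa+1)}\int_0^\infty q^\kappa b(q)\,dq=\frac{(-1)^k}{\Gamma(\kappa+k+1)}\int_0^\infty q^{\kappa+k}b^{(k)}(q)\,dq
\end{equation}
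(compare \cite[Section 3.2]{Hormander}). With a partition of unity we conclude that $Z_E(\kappa;f)$ extends to an entire function of $\kappa$. For $\kappa$ in a compact set and $f$ with fixed support, it is bounded by a $C^k$ norm of $f$. We set
\[
\cR_g(f)=\pi^{(1-n)/2}\,Z_E(-N/2;f).
\]

\begin{lemma}\label{lem:R}
The functional $\cR_g$ has the following properties.
\begin{itemize}
\item[i)] It does not depend on the energy $E$.
\item[ii)] If $f\in C_0^\infty(M)$, then $\cR_g(f\circ\pi)=\int_Mf\,d\!\vol_g$.
\item[iii)] If $\Omega:\cC_{\tilde g}\to\cC_g$ is a symplectic diffeomorphism that commutes with dilations and preserves $Q$, then $\cR_g(f)=\cR_{\tilde g}(f\circ\Omega)$.
\item[iv)] If $n$ is odd, $\cR_g(f)$ depends only on the derivatives of $f$ of order at most $(n-1)/2$ at the light cone $\{Q=0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
\textit{i)} The function $fQ^\kappa(E')^{-2\kappa-N}$ has degree $-N$. By \eqref{critical},
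\[
Z_{E'}(\kappa;f)=Z_E\big(\kappa;(E/E')^{2\kappa+N}f\big),\qquad\operatorname{Re}\kappa>-1 .
\]
Both sides are entire, because $(E/E')^{2\kappa+N}f$ is an entire family of smooth functions. At $\kappa=-N/2$ the extra factor equals $1$.

\textit{ii)} Take $E=\zeta(e_0)$, with $e_0$ a future unit timelike vector field. In an orthonormal frame beginning with $e_0$, the set $\{E=1\}$ consists of the covectors $(1,v)$ with $|v|\le1$. There $Q=1-|v|^2$ and $d\mu_E=d\!\vol_g\,dv$. Now
\[
\frac1{\Gamma(\kappa+1)}\int_{|v|<1}(1-|v|^2)^\kappa\,dv=\frac{\pi^{n/2}}{\Gamma(\kappa+1+n/2)},
\]
and at $\kappa=-N/2$ the right side is $\pi^{n/2}/\Gamma(1/2)=\pi^{(n-1)/2}$.

\textit{iii)} The function $E\circ\Omega$ is an energy and $\Omega$ preserves $d\lambda$. Hence $Z_E(\kappa;f)=Z_{E\circ\Omega}(\kappa;f\circ\Omega)$, and we apply \textit{i)}.

\textit{iv)} Here $k=N/2$ is an integer, and at $\kappa=-k$ the right side of \eqref{parts} equals $(-1)^{k-1}b^{(k-1)}(0)$.
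\end{proof}

\section{X-ray transform}\label{sec:xray}

Part \textit{ii)} of Lemma \ref{lem:R} was obtained with an energy adapted to the fibers. We now evaluate the same functional with an energy that is constant along geodesics.

By a \emph{slab} we mean a compact Lorentzian manifold $M\cong[0,1]\times\Sigma$, with $\Sigma$ closed and connected, on which the first coordinate has future timelike differential. Its boundary consists of two spacelike hypersurfaces $\Sigma_-$ and $\Sigma_+$. Every causal geodesic runs from $\Sigma_-$ to $\Sigma_+$ and meets both transversally. Let $h$ be the Riemannian metric induced by $-g$ on $\Sigma_-$, and let $\nu$ be the future unit normal. For $y\in\Sigma_-$ and $v\in T_y\Sigma_-$ with $|v|_h\le1$, let $c_{y,v}:[0,L(y,v)]\to M$ be the maximal geodesic with initial velocity $\nu+v$. Its proper time is
\[
\ell(y,v)=(1-|v|_h^2)^{1/2}L(y,v).
\]
The X-ray transform of $f\in C^\infty(M)$ is
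\[
Xf(y,v)=\int_0^{L(y,v)}f(c_{y,v}(s))\,ds .
\]
By transversality it is smooth up to $|v|_h=1$.

\begin{thm}\label{thm:santalo}
On any slab, for all $f\in C^\infty(M)$,
\[
\int_Mf\,d\!\vol_g=\bigg[\frac{\pi^{(1-n)/2}}{\Gamma(\kappa+1)}\int_{\Sigma_-}\int_{|v|_h<1}(1-|v|_h^2)^\kappa\,Xf(y,v)\,dv\,d\!\vol_h(y)\bigg]_{\kappa=-N/2},
\]
where the bracket is continued analytically from $\operatorname{Re}\kappa>-1$. In particular, $(\Sigma_-,h)$ and the proper times $\ell$ determine the volume of $M$. If $n$ is odd, the values of $\ell$ for $|v|_h$ near $1$ suffice.
\end{thm}

\begin{proof}
Let $E$ be the function on $\cC_g$ that is constant along the geodesic flow and equals $\zeta(\nu)$ over $\Sigma_-$. It is an energy. The set $\{E=1\}$ is parametrized by $(y,v,s)$ with $0\le s\le L(y,v)$, and $Q=1-|v|_h^2$ on it. The flow preserves $E$ and $d\lambda$, and hence $\mu_E$. Over $\Sigma_-$ the normal component of the velocity is $1$, so Gaussian normal coordinates show that $d\mu_E=ds\,dv\,d\!\vol_h$ at $s=0$. By invariance this holds for all $s$. The formula now follows from parts \textit{i)} and \textit{ii)} of Lemma \ref{lem:R}. For the last two statements take $f=1$ and use \eqref{parts} as in part \textit{iv)}.
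\end{proof}

For $n=3$ the formula becomes an integral over the light rays:
\[
\vol(M)=\frac1{4\pi}\int_{\Sigma_-}\int_{|\omega|_h=1}\frac{\partial}{\partial r}\big(rL(y,r\omega)\big)\Big|_{r=1}\,d\omega\,d\!\vol_h(y).
\]
Conjugate points are allowed in Theorem \ref{thm:santalo}. If each timelike geodesic is the only maximizing curve between its endpoints, the first variation formula recovers $\ell$ from $h$ and the time separation between $\Sigma_-$ and $\Sigma_+$. For such slabs the boundary distances therefore determine the volume in every dimension.

We return to $\R^N$. Let us call a cone $\cP$ \emph{admissible} if it is the interior of $C$, or if $n$ is odd and
\[
\cP=\{p\in C:1-\epsilon<|p'|/p_0<1\}\qquad\text{for some }\epsilon>0 .
\]

\begin{prop}\label{prop:volume}
If $\Omega_+=\Omega_-$ on $\R^N\times\cP$ for an admissible cone $\cP$, then $\cV(g)=0$.
\end{prop}

\begin{proof}
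Parts \textit{ii)} and \textit{iii)} of Lemma \ref{lem:R}, with $\Omega=\Omega_-$, give
\[
\int\chi_R\,d\!\vol_g-\int\chi_R\,dz=\cR_\eta(e_R),\qquad e_R(z,p)=\chi_R\big(z+a_-(z,p)\big)-\chi_R(z).
\]
We compute the right side with the energy $p_0$. It is the value at $\kappa=-N/2$ of
\begin{equation}\label{IR}
\frac{\pi^{(1-n)/2}}{\Gamma(\kappa+1)}\int_{|v|<1}(1-|v|^2)^\kappa I_R(v)\,dv,\qquad I_R(v)=\int_{\R^N}e_R\big(z,(1,v)\big)\,dz .
\end{equation}
Let $B$ be the closure of $\{v:(1,v)\in\cP\}$. It is the closed unit ball or, for $n$ odd, possibly a closed shell containing the unit sphere. In either case \eqref{parts} bounds the value of \eqref{IR} by $C\|I_R\|_{C^k(B)}$, with $C$ and $k$ independent of $R$.

For $v\in B$ we have $a_-=a_+$ by continuity. Every large $z$ lies in the region of \eqref{est} for at least one of the two signs. Hence $\partial_v^\beta a_-=O(\langle z\rangle^{1-m})$ on all of $\R^N\times B$. For large $R$ it follows that $\partial_v^\beta e_R$ is supported where $|z|$ is comparable to $R$, and that it is $O(R^{-m})$. Thus $\|I_R\|_{C^k(B)}=O(R^{N-m})$, and \eqref{relvol} completes the proof.
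\end{proof}

\section{The main theorem}\label{sec:main}

For a positive definite $n\times n$ matrix $\gamma$ put
\[
W(\gamma)=(\det\gamma)^{1/2}-1+\tfrac12\tr(\gamma^{-1}-I).
\]
Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\gamma^{-1}$. The inequality $e^u-1\ge u$ gives
\begin{equation}\label{convex}
W(\gamma)\ge\tfrac12\sum_{j=1}^n(\lambda_j-1-\log\lambda_j)\ge0,
\end{equation}
and $W(\gamma)=0$ only for $\gamma=I$. We shall show that $W$ has integral zero.

\begin{thm}\label{thm:main}
Let $n\ge1$, and let $g$ be a non-trapping Lorentzian metric on $\R^{1+n}$ that satisfies \eqref{decay} with $m>n+1$. For any admissible cone $\cP$ the following are equivalent.
\begin{itemize}
\item[i)] No geodesic with incoming momentum in $\cP$ has conjugate points.
\item[ii)] $\Omega_+=\Omega_-$ on $\R^{1+n}\times\cP$.
\item[iii)] $g$ is gauge equivalent to the Minkowski metric.
\end{itemize}
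In particular, if $g$ has no timelike conjugate points, then $(\R^{1+n},g)$ is isometric to Minkowski space.
\end{thm}

\begin{proof}
It is clear that \textit{iii)} implies \textit{i)}, and \textit{i)} implies \textit{ii)} by Proposition \ref{prop:scatter}. Assume \textit{ii)}. By Proposition \ref{prop:volume}, $\cV(g)=0$.

Choose a unit $p\in\cP$, put it at rest, and define $F$ by \eqref{defF}. For momenta near $p$ we may write $\Omega$ and $a$ without a sign, and \eqref{est} holds for all large $z$. In particular
\begin{equation}\label{Ffar}
\partial^\alpha(F(z)-z)=O(\langle z\rangle^{1-m-|\alpha|}).
\end{equation}

We first show that $F$ is a diffeomorphism. Take $L$ so large that $DF$ is invertible for $|z|\ge L$. By \eqref{sync}, the geodesics $F(\cdot,y)$ are normal to the immersed spacelike hypersurface $F(-L,\cdot)$, and the singular points of $DF$ are its focal points. Let $U$ be the set of $y$ for which there is no focal point with $|s|\le L$. It is open and contains $\{|y|\ge L\}$. If $y\notin U$, the focal point lies in the open interval $(-L,L)$. The index form of the hypersurface, on fields that vanish at $s=L$, then takes a negative value. This persists for nearby $y$ and forces a focal point there too. So $U$ is also closed, and $U=\R^n$. Thus $F$ is a local diffeomorphism. It is proper by \eqref{Ffar}, so it is a diffeomorphism, and in fact a gauge transform.

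Proposition \ref{prop:gauge} and \eqref{sync} now give $\gamma>0$, $\gamma-I=O(\langle z\rangle^{-m})$ and
\begin{equation}\label{one}
\int_{\R^N}\big((\det\gamma)^{1/2}-1\big)\,ds\,dy=0 .
\end{equation}

Next we vary the momentum. Fix $y,w\in\R^n$ and define $p_\epsilon$ by $p_\epsilon^\sharp=(\langle\epsilon w\rangle,\epsilon w)$. The curves
\[
s\mapsto F^{-1}\pi\Omega\big((0,y)+sp_\epsilon^\sharp,\,p_\epsilon\big)
\]
are geodesics of $ds^2-\gamma$. Let $J(s)$ be the spatial part of their derivative at $\epsilon=0$. That derivative equals $(0,sw)+DF^{-1}\,\partial_pa\,\partial_\epsilon p_\epsilon$, so
\begin{equation}\label{Jfar}
J(s)=sw+O(|s|^{1-m})\qquad\text{as }s\to\pm\infty .
\end{equation}
On the other hand, let $-\xi$ be the spatial part of the covector of a geodesic of $ds^2-\gamma$. Hamilton's equations read $\dot y=\gamma^{-1}\xi$ and $\dot\xi=O(|\xi|^2)$. Linearizing at $\xi=0$ gives $J'=\gamma^{-1}c$ with a constant vector $c$. Comparison with \eqref{Jfar} shows first that $c=w$ and then, as $w$ is arbitrary, that
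\begin{equation}\label{two}
\int_{-\infty}^\infty\big(\gamma^{-1}(s,y)-I\big)\,ds=0\qquad\text{for every }y .
\end{equation}
By \eqref{one} and \eqref{two}, $\int W(\gamma)\,ds\,dy=0$. Then \eqref{convex} gives $\gamma=I$, that is, $F^*g=\eta$.
\end{proof}

The linearization of this theorem is false. Let $f\ne0$ be real, with $\hat f$ smooth and compactly supported in $\{|\tau|>|\xi|\}$. By the Fourier slice identity, $f$ integrates to zero over every causal line. Hence $(1+\epsilon f)\eta$ does not scatter to first order in $\epsilon$, although its linearized scalar curvature is a nonzero multiple of $\Box f$. In \cite{Salazar} such functions are excluded by compact support in $x$. Here they are detected by $W$, which is quadratic near $\gamma=I$.

The same method applies to closed Cauchy surfaces. Nothing is assumed about the curvature or the geodesic flow of $\Sigma$.

\begin{thm}\label{thm:slab}
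Let $(\Sigma,h)$ be a closed connected Riemannian manifold, and let $T>0$. Suppose that a slab $(M,g)$ has the timelike lens data of $([0,T]\times\Sigma,\,dt^2-h)$. That is, $\Sigma_\pm$ are identified with $(\Sigma,h)$, and for $|v|_h<1$ the geodesic $c_{y,v}$ has proper time $T(1-|v|_h^2)^{1/2}$ and ends at $\exp_y(Tv)$. Then $M$ is isometric to that product, by a map that respects the identifications.
\end{thm}

\begin{proof}
A slab is the region between two compact Cauchy surfaces of a globally hyperbolic spacetime. So there is a longest causal curve from $\Sigma_-$ to $\Sigma_+$, and a longest one from $\Sigma_-$ to any given point of $M\setminus\Sigma_-$. These curves are timelike geodesics normal to $\Sigma_-$ (see \cite{BEE}). Hence no causal curve is longer than $T$, and the map $F(s,y)=c_{y,0}(s)$ sends $[0,T]\times\Sigma$ onto $M$.

Each $c_{y,0}$ has length $T$, so it maximizes the distance from $\Sigma_-$. Therefore these geodesics have no focal points and do not meet each other for $s<T$. At $s=T$ they are transversal to $\Sigma_+$, and $F(T,\cdot)$ is the given identification. Thus $F$ is a diffeomorphism, and $F^*g=ds^2-\gamma$ with $\gamma|_{s=0}=h$.

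Write $\gamma(s,y)$ as a matrix in an $h$-orthonormal basis of $T_y\Sigma$. Linearizing Hamilton's equations as above, we find that the endpoint of $c_{y,v}$ has derivative $\int_0^T\gamma^{-1}ds$ at $v=0$. By hypothesis this equals $TI$. Moreover $L\equiv T$, so Theorem \ref{thm:santalo} gives $\vol(M)=T\vol(\Sigma,h)$. These two facts say that $\int W(\gamma)\,ds\,d\!\vol_h=0$. By \eqref{convex}, $\gamma=h$.
\end{proof}

\section{The rate of decay}\label{sec:rate}

We show that for $n=1$ the condition $m>2$ cannot be weakened. The construction adapts the classical one of Zoll surfaces of revolution \cite{Besse}. We do not know the best rate for $n\ge2$.

Introduce global coordinates $(\alpha,\beta)$ on $\R^2$ by $t\pm x=\sinh(\alpha\pm\beta)$. Then
\[
\eta=(\cosh^2\alpha+\sinh^2\beta)(d\alpha^2-d\beta^2).
\]
Let $\psi\in C_0^\infty(-1,1)$ be even and nonzero, with $|\psi'|<1$. Let $\rho(\alpha)$ be the inverse of the function $\rho\mapsto\rho+\psi(\rho)$, and put
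\[
g=\big(\cosh^2\rho(\alpha)+\sinh^2\beta\big)(d\alpha^2-d\beta^2)
=\Big(1+\frac{\cosh^2\rho(\alpha)-\cosh^2\alpha}{\langle t+x\rangle\langle t-x\rangle}\Big)\eta .
\]
This metric is conformal to $\eta$, so it is globally hyperbolic. It equals $\eta$ outside the strip $|\alpha|\le1$. In the strip, $\langle t+x\rangle$ and $\langle t-x\rangle$ are both comparable to $\langle z\rangle$, so \eqref{decay} holds with $m=2$. If $g$ were flat, the logarithm of the conformal factor would solve $(\partial_\alpha^2-\partial_\beta^2)u=0$. It vanishes for $\alpha<-1$, so it would vanish everywhere, and then $\psi=0$. Thus $g$ is not flat.

Along a future timelike geodesic with proper time $s$, define $\sigma$ by $ds=(\cosh^2\rho+\sinh^2\beta)\,d\sigma$. The variables separate:
\[
\frac{d^2\beta}{d\sigma^2}=-\sinh\beta\cosh\beta,\qquad
\frac{d\alpha}{d\sigma}=(c+\cosh^2\rho)^{1/2},
\]
where $c=(d\beta/d\sigma)^2+\sinh^2\beta\ge0$ is constant. Every timelike geodesic therefore crosses the strip. During the crossing, the increments of $\sigma$ and of $\int\cosh^2\rho\,d\sigma$ are
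\[
\int_{-1}^1\frac{(1+\psi'(\rho))\cosh^{2j}\rho}{(c+\cosh^2\rho)^{1/2}}\,d\rho,\qquad j=0,1 .
\]
These do not depend on $\psi$, because $\psi'$ is odd. Neither does the equation for $\beta$. So the geodesic leaves the strip at the same point, with the same velocity and after the same proper time, as in Minkowski space.

Consequently the scalar normal Jacobi field that equals $1$ before the strip equals $1$ after it. Replace $\psi$ by $\theta\psi$ with $0\le\theta\le1$. The field depends continuously on $\theta$ and is identically $1$ for $\theta=0$. At the first $\theta$ for which it had a zero, that zero would be double, which is impossible. So the field is positive for $\theta=1$, and Sturm's separation theorem excludes conjugate points. We have obtained the following.

\begin{prop}
There is a non-flat globally hyperbolic metric on $\R^{1+1}$ that has no timelike conjugate points and satisfies \eqref{decay} with $m=2$.
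\end{prop}

\section{Presence of potentials}\label{sec:pot}

Let $n\ge2$. Let $\mathcal A$ be a real one-form and $V>-1$ a real function, both smooth and compactly supported in $\R^{1+n}$. By a \emph{charged trajectory} we mean a future timelike critical curve of
\[
-\int\sqrt{1+V}\,ds+\int\mathcal A,
\]
where $s$ is proper time. These are the classical paths of the relativistic Schr\"odinger equation of \cite{Salazar} with a mass term. Two points on a trajectory are conjugate if a solution of the linearized equation, not tangent to the trajectory, vanishes at both. For Newton's equation with a time-dependent potential, Hopf rigidity was studied by Bialy and Polterovich \cite{BP}.

\begin{thm}
Let $g$ be as in Theorem \ref{thm:main}, with $n\ge2$. Suppose that neither the timelike geodesics nor the charged trajectories have conjugate points. Then $g$ is gauge equivalent to $\eta$, $V=0$, and $\mathcal A=d\varphi$ for some $\varphi\in C_0^\infty(\R^{1+n})$.
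\end{thm}

\begin{proof}
By Theorem \ref{thm:main} we may assume $g=\eta$. Write $\mathcal A=A_0\,dt+A\cdot dx$ and $\mu=\sqrt{1+V}$, and choose $T$ so that the potentials are supported in $|t|<T$. With $t$ as parameter and $v=\dot x$, the Lagrangian and the momentum are
\[
\mathcal L=-\mu\sqrt{1-|v|^2}+A_0+A\cdot v,\qquad \xi=k+A,\qquad v=\frac{k}{\sqrt{\mu^2+|k|^2}} .
\]
The Lagrangian is strictly convex in $v$. Since $\dot\xi=\partial_x\mathcal L$ is bounded, the trajectories exist for all $t$.

Fix $p\in\R^n$. Let $x(t,y)$ be the trajectory with position $y$ and momentum $p$ at time $-T$. The proof of Lemma \ref{lem:focal}, with the second variation of $\int\mathcal L\,dt$ as index form, shows that $\partial_yx$ is always invertible. For each $t$ the map $x(t,\cdot)$ is a translation outside a compact set, so it is a diffeomorphism. Define $u$ by
\[
u(x(T,y))=\int_{-T}^T\big(\mathcal L-p\cdot v+\langle p\rangle\big)\,dt,
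\]
where the integral is taken along $x(\cdot,y)$. The function $u$ has compact support. By the first variation formula, the momentum at time $T$ is $p+\nabla u$. The free motion from time $T$ to time $t>T$ has Jacobian matrix $I+(t-T)G\,\nabla^2u$ with $G>0$. It is invertible for all $t>T$, so $\nabla^2u\ge0$. A convex function of compact support vanishes, and hence $u=0$.

Take $p=\lambda\omega$ with $|\omega|=1$. The identity $u=0$ becomes
\begin{equation}\label{action}
\int_{-T}^T\big(A_0+A\cdot v+r\big)\,dt=0,
\end{equation}
where
\[
r=\langle\lambda\rangle-\lambda+\tfrac\lambda2\big(|v-\omega|^2+1-|v|^2\big)-\mu\sqrt{1-|v|^2}.
\]
As $\lambda\to\infty$ we have $k=\lambda\omega+O(1)$. Thus $v-\omega$, $\sqrt{1-|v|^2}$ and $r$ are all $O(\lambda^{-1})$. In the limit, \eqref{action} says that $A_0+\omega\cdot A$ integrates to zero over every light ray of direction $(1,\omega)$.

We now argue as in \cite{Salazar}. The Fourier transform $\hat A_0+\omega\cdot\hat A$ vanishes at $(\tau,\xi)$ whenever $\tau+\omega\cdot\xi=0$. For $|\tau|<|\xi|$, the corresponding vectors $(1,\omega)$ span the hyperplane orthogonal to $(\tau,\xi)$. So $\hat{\mathcal A}$ is parallel to $(\tau,\xi)$ there, and the Fourier transform of $d\mathcal A$ vanishes on an open cone. It is entire, so $d\mathcal A=0$. Hence $\mathcal A=d\varphi$. The function $\varphi$ is constant outside a large ball, and we may take that constant to be zero.

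An exact form does not affect the trajectories, so we may now use \eqref{action} with $\mathcal A=0$. In this case $\dot k=-\sqrt{1-|v|^2}\,\nabla\mu=O(\lambda^{-1})$. Therefore $v-\omega=O(\lambda^{-2})$ and $1-|v|^2=\mu^2\lambda^{-2}+O(\lambda^{-4})$, which gives
\[
r=-\frac{V}{2\lambda}+O(\lambda^{-3}).
\]
So $V$ integrates to zero over every light ray. Its Fourier transform is entire and vanishes for $|\tau|<|\xi|$, and therefore $V=0$.
\end{proof}

\section*{Appendix A: Auxiliary results}
\subsubsection*{Asymptotics of causal geodesics}

We prove Lemma \ref{lem:wave} for the sign $+$; the other sign is symmetric. Let $H=g^{-1}-\eta^{-1}$, which obeys the bounds \eqref{decay}. Hamilton's equations are
\[
\dot z=\zeta^\sharp+H(z)\zeta,\qquad\dot\zeta=-\tfrac12\,\partial H(z)(\zeta,\zeta).
\]

\emph{Every causal geodesic has an asymptote.} A future causal geodesic eventually stays where $g$ is close to $\eta$, because it is not trapped. There $|dx/dt|\le2$, so $t$ is a parameter and $t\to+\infty$. Also $|d\zeta/dt|\le C\langle t\rangle^{-m-1}|\zeta|$. By Gronwall's inequality $\zeta$ tends to a nonzero limit $p$, which lies in $C$. So $t$ is comparable to the affine parameter $s$, the geodesic is future complete, and $\zeta-p=O(s^{-m})$. Then $\dot z-p^\sharp=O(s^{-m})$, so $z(s)-sp^\sharp$ converges. The same argument gives past completeness.

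\emph{Every asymptote comes from exactly one geodesic.} A curve $z(s)=z+sp^\sharp+a(s)$, $\zeta(s)=p+b(s)$ with $a,b\to0$ solves Hamilton's equations if and only if
\begin{align*}
b(s)&=\frac12\int_s^\infty\partial H(z(\sigma))\big(\zeta(\sigma),\zeta(\sigma)\big)\,d\sigma,\\
a(s)&=-\int_s^\infty\Big(b(\sigma)^\sharp+H(z(\sigma))\zeta(\sigma)\Big)\,d\sigma .
\end{align*}
Replace $z,s,a$ by $Rz,Rs,Ra$. The equations keep their form, with $H$ replaced by $H_R=H(R\,\cdot)$, and
\[
|\partial^\alpha H_R(w)|\le C_\alpha R^{-m}|w|^{-m-|\alpha|}.
\]
Let the rescaled parameters range over $\frac12<|z|<2$, $\frac14<|p|<4$, $z\cdot p^\sharp>-\frac34|z||p|$. Here $p$ need not be causal. Then $|z+sp^\sharp|\ge c(1+s)$ for $s\ge0$.

Substitute the first equation into the second. We obtain a fixed point problem on a small ball of the space of continuous pairs $(a,b)$ with the norm
\[
\sup_{s\ge0}\big((1+s)^{m-1}|a(s)|+(1+s)^m|b(s)|\big).
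\]
The map is smooth in $(a,b,z,p)$, and it is $O(R^{-m})$ together with each of its derivatives. Indeed, whenever a derivative in $p$ produces a factor $\sigma$, it also produces one more derivative of $H_R$. For large $R$ the contraction principle gives a unique fixed point. It depends smoothly on $(z,p)$ and is $O(R^{-m})$ with all derivatives. Evaluating it at $s=0$ and undoing the scaling defines $\Omega_+$ in the region of \eqref{est} and proves that estimate.

Any solution with $a,b\to0$ satisfies $a=O(s^{1-m})$ and $b=O(s^{-m})$. Restarted from a late point and rescaled, it lies in the small ball. Hence it is unique.

\emph{Properties of $\Omega_+$.} For arbitrary $(z,p)\in\cC_\eta$ put $\Omega_+(z,p)=\phi_{-s}\Omega_+(z+sp^\sharp,p)$ with $s$ large. Conservation of $Q$ gives $Q\circ\Omega_+=Q_0$, so the geodesic is causal and the flow is defined. The map is smooth up to the boundary, and by the two preceding steps it is a bijection onto $\cC_g$. Uniqueness shows that it intertwines the flows and commutes with dilations.

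Finally, let $\phi_s^0$ be the free flow and $\varpi$ the symplectic form. Both flows preserve $\varpi$, so
\[
\Omega_+^*\varpi-\varpi=(\phi_s^0)^*\big(db_+\wedge dz+dp\wedge da_+ +db_+\wedge da_+\big)
\]
for every $s$. At a fixed point $(z,p)$, \eqref{est} shows that the pullbacks of $dz$, $da_+$ and $db_+$ are $O(s)$, $O(s^{1-m})$ and $O(s^{-m})$. Letting $s\to\infty$ gives $\Omega_+^*\varpi=\varpi$. So the bijection $\Omega_+$ is a symplectic diffeomorphism. \qed

\begin{thebibliography}{99}
\bibitem{ADH} Andersson, L., Dahl, M., Howard, R. \emph{Boundary and lens rigidity of Lorentzian surfaces}. Trans. Amer. Math. Soc. 348 (1996), 2307--2329.
\bibitem{BM} Bavard, C., Mounoud, P. \emph{Sur les surfaces lorentziennes compactes sans points conjugu\'es}. Geom. Topol. 17 (2013), 469--492.
\bibitem{BEE} Beem, J. K., Ehrlich, P. E., Easley, K. L. \emph{Global Lorentzian Geometry}, 2nd ed. Marcel Dekker, 1996.
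\bibitem{BFS} Bernig, A., Faifman, D., Solanes, G. \emph{Crofton formulas in pseudo-Riemannian space forms}. Compos. Math. 158 (2022).
\bibitem{Besse} Besse, A. L. \emph{Manifolds All of Whose Geodesics Are Closed}. Springer, 1978.
\bibitem{BP} Bialy, M., Polterovich, L. \emph{Hopf-type rigidity for Newton equations}. Math. Res. Lett. 2 (1995), 695--700.
\bibitem{BI} Burago, D., Ivanov, S. \emph{Riemannian tori without conjugate points are flat}. Geom. Funct. Anal. 4 (1994), 259--269.
\bibitem{Croke} Croke, C. B. \emph{Rigidity and the distance between boundary points}. J. Differential Geom. 33 (1991), 445--464.
\bibitem{CK} Croke, C. B., Kleiner, B. \emph{A rigidity theorem for simply connected manifolds without conjugate points}. Ergodic Theory Dynam. Systems 18 (1998), 807--812.
\bibitem{GG} Green, L., Gulliver, R. \emph{Planes without conjugate points}. J. Differential Geom. 22 (1985), 43--47.
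\bibitem{GMT} Guillarmou, C., Mazzucchelli, M., Tzou, L. \emph{Asymptotically Euclidean metrics without conjugate points are flat}. arXiv:1909.01488.
\bibitem{Guillemin} Guillemin, V. \emph{A new proof of Weyl's formula on the asymptotic distribution of eigenvalues}. Adv. Math. 55 (1985), 131--160.
\bibitem{Hopf} Hopf, E. \emph{Closed surfaces without conjugate points}. Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 47--51.
\bibitem{Hormander} H\"ormander, L. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem{LOY} Lassas, M., Oksanen, L., Yang, Y. \emph{Determination of the spacetime from local time measurements}. Math. Ann. 365 (2016), 271--307.
\bibitem{Michel} Michel, R. \emph{Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}. Invent. Math. 65 (1981), 71--83.
\bibitem{ORS1} Oksanen, L., Rakesh, Salo, M. \emph{Rigidity in the Lorentzian Calder\'on problem with formally determined data}. arXiv:2409.18604.
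\bibitem{ORS2} Oksanen, L., Rakesh, Salo, M. \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}. arXiv:2608.13116.
\bibitem{PW} Paternain, G., Woolgar, E. \emph{Conformal boundary rigidity from null geodesic travel times}. arXiv:2606.28689.
\bibitem{Riesz} Riesz, M. \emph{L'int\'egrale de Riemann--Liouville et le probl\`eme de Cauchy}. Acta Math. 81 (1949), 1--223.
\bibitem{Salazar} Salazar, R. \emph{Determination of time-dependent coefficients for a hyperbolic inverse problem}. Inverse Problems 29 (2013), 095015.
\bibitem{Stefanov1} Stefanov, P. \emph{Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials}. Math. Z. 201 (1989), 541--559.
\bibitem{Stefanov2} Stefanov, P. \emph{The Lorentzian scattering rigidity problem and rigidity of stationary metrics}. arXiv:2212.13213.
\bibitem{UYZ} Uhlmann, G., Yang, Y., Zhou, H. \emph{Travel time tomography in stationary spacetimes}. J. Geom. Anal. 31 (2021).
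\end{thebibliography}
\end{document}
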